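\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Regularity of steady vortex sheets between non-parallel streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak solutions of the three-dimensional stationary Euler, or magnetohydrostatic, equations which jump across an interface. We show that the interface is $C^{1,1/2}$ wherever the field is close in $L^2$, at one scale, to a pair of non-parallel constant vectors. The interface is not assumed to be a graph or to have finite area, and the solution is not assumed to minimize an energy. As a consequence, a Lipschitz sheet in a bounded flow is regular at almost every point where the two traces are not parallel. For potential and Beltrami flows the regular part is real analytic.
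\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be an interface which divides $\R^3$ into two open sets $\Omega^\pm$, with characteristic functions $\chi^\pm$. We study the stationary Euler system
\begin{equation}\label{euler}
\begin{cases}
\dv(u\otimes u)+\nabla p=F & \text{in $B_1$,}\\
\dv(\chi^+u)=\dv(\chi^-u)=0 & \text{in $B_1$,}
\end{cases}
\end{equation}
with $u\in L^2$, $p\in L^1$ and $F\in L^\infty$. The vorticity is under control inside each phase, but may concentrate on $\Gamma$. For smooth $\Gamma$, the system says that $u$ is tangent to $\Gamma$ from both sides and that $p$ is continuous. The model case is a potential flow, $u=\nabla\varphi^\pm$ in $\Omega^\pm$, with $F=0$:
$$
\Delta\varphi^\pm=0\ \text{ in }\Omega^\pm,\qquad \p_\nu\varphi^\pm=0,\quad |\nabla\varphi^+|^2-|\nabla\varphi^-|^2=\text{const}\ \text{ on }\Gamma .
$$

Our subject is the smoothness of the vortex sheet $\Gamma$. In the plane, the stream function turns this into a two-phase Bernoulli problem, which is well understood after the work of Alt, Caffarelli and Friedman \cite{ACF}, Caffarelli \cite{C1,C2}, and De Silva, Ferrari and Salsa \cite{DFS}. That theory rests on the comparison principle. In three dimensions, without symmetry, there is no stream function and no comparison principle is available.

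The closest results we know require a sheet which is already controlled at every small scale. The higher regularity theory of Kinderlehrer, Nirenberg and Spruck \cite{KNS} starts from classical solutions. So do the analyticity theorems for three-dimensional free surfaces of Craig and Matei \cite{CM} and of Hilder, To and Wahl\'en \cite{HTW}, which rely on surface tension. For time-dependent sheets in the plane, Lebeau \cite{Le} obtained analyticity from $C^{1,\alpha}$ regularity, and Wu \cite{Wu} from a chord-arc condition together with local smallness in BMO. To our knowledge there was no regularity theorem for rough steady sheets in three dimensions.

We prove such a theorem when the two streams cross at a nonzero angle. Section 2 contains the precise definitions. Briefly, $\Gamma$ is an \emph{$M$-sheet} if both of its sides are uniform domains with constant $M$. This allows Lipschitz graphs of any slope, as well as fractal surfaces of dimension larger than two. The \emph{constant $\Lambda$} of a solution bounds the force and the vorticity inside the phases. For $0<\kappa<1$ let
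$$
\cU_\kappa=\{U=(U^+,U^-)\in\R^3\times\R^3:\ |U^\pm|\le 1/\kappa,\ |U^+\times U^-|\ge\kappa\},
$$
and define the excess by
$$
E(x,r;U)^2=\frac1{|B_r|}\int_{B_r(x)}\chi^+|u-U^+|^2+\chi^-|u-U^-|^2 .
$$
We call a point of $\Gamma$ \emph{regular} if, near that point, $\Gamma$ is a $C^{1,1/2}$ surface, $u$ is $C^{0,1/2}$ up to $\Gamma$ from each side, and the traces satisfy $u^+\times u^-\ne0$.

\begin{thm}[Small excess implies $C^{1,1/2}$]\label{main}
There are $\bar\eps,\bar\rho>0$, depending only on $M$ and $\kappa$, with the following property. Let $(u,p)$ be a solution in $B_1$ with constant $\Lambda$ across an $M$-sheet $\Gamma\ni0$. If
$$
E(0,1;U)\le\bar\eps\ \text{ for some }U\in\cU_\kappa,\qquad \Lambda\le\bar\eps,
$$
then all points of $\Gamma\cap B_{\bar\rho}$ are regular. In this ball $\Gamma$ is a graph in the direction $U^+\times U^-$, with $C^{1,1/2}$ norm bounded in terms of $M$ and $\kappa$.
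\end{thm}

By scaling, a point is regular as soon as $u$ has non-parallel limits there from the two sides, even if only in the $L^2$ mean. When nothing is known about the limits we have the following.

\begin{thm}[Partial regularity]\label{partial}
Let $(u,p)$ be a solution in $B_1$ across an $M$-sheet $\Gamma$, with $|u|\le1/\kappa$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is a Lipschitz graph, then at $\mathcal H^2$-almost every $x\in\Gamma\cap B_1$ the non-tangential limits $u^\pm(x)$ exist, and $x$ is regular if and only if they are not parallel.
\item[(b)] Assume that $|u(x)\times u(y)|\ge\kappa$ whenever $x\in\Omega^+\cap B_1$ and $y\in\Omega^-\cap B_1$ both have distance at least $|x-y|/(4M)$ from $\Gamma$. Then the regular points form an open dense subset of $\Gamma\cap B_1$. If moreover $\Gamma$ is a Lipschitz graph, the remaining points of $\Gamma\cap B_{1/2}$ form a set of Hausdorff dimension strictly less than two.
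\end{enumerate}
\end{thm}

\begin{thm}[Analyticity]\label{analytic}
Let $(u,p)$ be a solution such that $\curl u=\lambda^\pm u$ and $F=F^\pm$ in $\Omega^\pm$, with constants $\lambda^\pm\in\R$ and $F^\pm\in\R^3$. Near every regular point $\Gamma$ is real analytic, and $u$ extends analytically across $\Gamma$ from each side.
\end{thm}

Theorem \ref{main} fails for parallel streams. Indeed, if $\Gamma=\{x_3=h(x_2)\}$ with $h$ an arbitrary Lipschitz function, then $u=\pm e_1$ in $\Omega^\pm$, $p=0$, is a solution with zero excess. Some hypothesis on the phases is needed as well: two horizontal constant vectors, alternating on an arbitrary family of horizontal layers, also give zero excess. We do not know whether non-regular points can actually occur in Theorem \ref{partial}(b).

The proof of Theorem \ref{main} is an improvement of flatness by compactness and linearization. This scheme goes back to De Giorgi. We follow the form given to it for Bernoulli problems by De Silva \cite{D}, including the use of reflections for the linearized problem. In our case that problem has the symbol
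\begin{equation}\label{symbol}
\frac{q(\xi)}{|\xi|},\qquad q(\xi)=(U^+\cdot\xi)^2+(U^-\cdot\xi)^2,\quad \xi\in\R^2,
\end{equation}
which is elliptic exactly when $U^+\times U^-\neq0$. This condition is classical in the stability theory of current-vortex sheets \cite{Sy,SWZ}.

The main difficulty is compactness, since we have no Harnack inequality, monotonicity formula or minimality to work with. We obtain it from two facts. First, the excess controls the height of the sheet and the volume of its overhangs. The maximal function argument used for this is borrowed from the Lipschitz approximation of minimal surfaces. Second, the momentum equation and the tangency condition combine into an identity with a positive quadratic part, which prevents energy from concentrating on the sheet. The test field is the one in Allard's tilt-excess inequality \cite{Al}, and the identity is a local, stationary relative of the virial identity of Benjamin and Olver \cite{BO}.

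The system \eqref{euler} describes two fluids of densities $\varrho^\pm$ under gravity, with $u$ equal to $\sqrt{\varrho^\pm}$ times the velocity. It also describes a plasma at rest, with magnetic field $u$ and thermal pressure $-p-|u|^2/2$. Then $\Gamma$ is a current sheet \cite{Pa}, and the case $\curl u=\lambda^\pm u$, $F=0$ is that of the stepped-pressure equilibria used to model stellarators \cite{H}. Such equilibria were constructed by KAM methods by Bruno and Laurence \cite{BL} and by Enciso, Luque and Peralta-Salas \cite{ELP}. On the other hand, Qu, Hudson, Dewar, Loizu and Hole \cite{Q} gave numerical evidence that their interfaces can become fractal far from symmetry. For the sheets considered here, Theorems \ref{main} and \ref{analytic} exclude this at every point where the field has non-parallel one-sided limits. No Diophantine condition is involved.

Section 2 gives the definitions and treats the linearized problem. The height estimate and the energy identity are proved in Section 3, and the improvement of flatness in Section 4. Theorems \ref{main} and \ref{partial} are deduced in Section 5. The Appendix contains the proof of Theorem \ref{analytic}.

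\section{Preliminaries}

\noindent\textbf{Notation.} We write $x=(x',x_3)$, $B_r^\pm=B_r\cap\{\pm x_3>0\}$ and $B_r'=B_r\cap\{x_3=0\}$. A pair $U\in\cU_\kappa$ is \emph{horizontal} if $U^\pm_3=0$, which can always be arranged by a rotation. We set $D_\pm=U^\pm\cdot\nabla$. Constants depending only on $M$ and $\kappa$ are called universal.

\begin{defn}
Let $M\ge1$. A closed set $\Gamma\subset\R^3$ is an \emph{$M$-sheet} if its complement is the disjoint union of two domains $\Omega^\pm$ of diameter at least one, with $\p\Omega^\pm=\Gamma$, each of which is $M$-uniform. This means that any two points $x,y$ of the domain are joined in it by a curve of length at most $M|x-y|$ such that, for every point $z$ of the curve, the shorter of the two arcs ending at $z$ has length at most $M\dist(z,\Gamma)$.
\end{defn}

This class is preserved by rigid motions and by dilations with factor at least one.

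\begin{lem}\label{geom}
There is $K=K(M)\ge8M$ such that the following hold for every $M$-sheet $\Gamma$, every $x\in\Gamma$ and $0<r\le1$.
\begin{enumerate}
\item[(i)] Each of the sets $\Omega^\pm\cap B_r(x)$ contains a ball of radius $r/K$. In particular $|\Gamma|=0$.
\item[(ii)] Let $s\in\{1,2\}$ and $w\in W^{1,s}_{loc}(\Omega^\pm\cap B_{Kr}(x))$ with $\nabla w\in L^s$. Then $w$ agrees in $\Omega^\pm\cap B_r(x)$ with a function $\tilde w\in W^{1,s}(B_r(x))$ such that
$$\|\nabla\tilde w\|_{L^s(B_r(x))}\le K\|\nabla w\|_{L^s(\Omega^\pm\cap B_{Kr}(x))}.$$
\end{enumerate}
Moreover, every sequence of $M$-sheets through $0$ has a subsequence $\Gamma_k$ converging locally in the Hausdorff distance to an $M$-sheet $\Gamma$, in such a way that each compact subset of $\Omega^\pm$ lies in $\Omega_k^\pm$ for large $k$. In particular $\chi_k^\pm\to\chi^\pm$ almost everywhere.
\end{lem}

\begin{proof}
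For (i), join a point of $\Omega^\pm$ very close to $x$ to one at distance at least $1/3$ from $x$, and center the ball where the curve meets $\p B_{r/6}(x)$. Thus $\Gamma$ has no points of density one.

For (ii), rescale to $r=1$ and let $\Omega=\Omega^\pm$. Uniform domains support a Poincar\'e inequality \cite[Theorem 4.4]{BS}: for some constant $c$,
$$\|w-c\|_{L^s(\Omega\cap B_2(x))}\le C(M)\|\nabla w\|_{L^s(\Omega\cap B_K(x))}.$$
By Jones' theorem \cite[Theorem 1]{J} there is an extension operator $W^{1,s}(\Omega)\to W^{1,s}(\R^3)$ with norm at most $C(M)$. Apply it to the product of $w-c$ with a cutoff, add $c$, and enlarge $K$.

Finally, pass to a subsequence along which the closures of $\Omega_k^\pm$ converge to closed sets $Z^\pm$. Then $\Gamma_k\to\Gamma:=Z^+\cap Z^-$, and we set $\Omega^\pm=\R^3\setminus Z^\mp$. The balls in (i) pass to the limit, which gives $\p\Omega^\pm=\Gamma$. The curves pass to the limit by the Arzel\`a--Ascoli theorem.
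\end{proof}

From now on $r_0=1/K$.

\begin{defn}
A pair $(u,p)\in L^2(B_1)\times L^1(B_1)$ is a \emph{solution with constant $\Lambda$} across $\Gamma$ if \eqref{euler} holds in distributions with $|F|\le\Lambda$, and there are fields $A^\pm\in L^2(B_1)$ such that
\begin{equation}\label{vort}
u-A^\pm\text{ is a gradient in }\Omega^\pm\cap B_1,\qquad |\curl A^\pm|\le\Lambda(1+|u|)\ \text{ in }B_1 .
\end{equation}
\end{defn}

If $B_r(x)\subset B_1$, then $(u,p)(x+r\,\cdot)$ is a solution with constant $r\Lambda$.

\smallskip
\noindent\textbf{Remark.} Potential flows satisfy \eqref{vort} with $A^\pm=0$. If $\Gamma$ is a Lipschitz graph and $\curl u$ is bounded in each phase, \eqref{vort} holds locally: take for $A^\pm$ the extension of $u|_{\Omega^\pm}$, as a one-form, by reflection in the graph. If $\curl u=\lambda^\pm u$ in $\Omega^\pm$, take for $A^\pm$ a vector potential of the divergence-free field $\lambda^\pm\chi^\pm u$. Then $u-A^\pm$ is curl-free in $\Omega^\pm$, so \eqref{vort} holds near any point where $\Gamma$ is a locally flat topological surface.
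\smallskip

Inside the phases $\dv u=0$ and $|\curl u|\le\Lambda(1+|u|)$. Suppose $\Lambda\le1$, $B_d(z)\subset\Omega^\pm\cap B_1$, and $V$ is a universally bounded constant vector. The interior $L^s$ estimates for the div-curl system, with $s=2$ and then $s=6$, give
\begin{equation}\label{interior}
\sup_{B_{d/2}(z)}|u-V|+d^{1/2}[u]_{C^{0,1/2}(B_{d/2}(z))}\le C\big(d^{-3/2}\|u-V\|_{L^2(B_d(z))}+\Lambda d\big).
\end{equation}

We turn to the linearized problem. For a horizontal $U\in\cU_\kappa$ and a constant $c$, it reads
\begin{equation}\label{linear}
\begin{cases}
\Delta w^\pm=0&\text{in }B_\rho^\pm,\\
\p_3w^\pm=D_\pm h&\text{on }B'_\rho,\\
D_+w^+-D_-w^-=c&\text{on }B_\rho'.
\end{cases}
\end{equation}
Here $w^\pm\in H^1(B_\rho^\pm)$ and $h\in L^2(B_\rho')$. The last line holds in distributions for the traces, and the first two mean that
\begin{equation}\label{weaklin}
\int_{B_\rho^\pm}\nabla w^\pm\cdot\nabla\psi=\pm\int_{B_\rho'}h\,D_\pm\psi\qquad\text{for all }\psi\in C_c^\infty(B_\rho).
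\end{equation}

\begin{lem}\label{smooth}
If $(w^\pm,h)$ solves \eqref{linear}, then $h$ is smooth, $w^\pm$ are smooth up to $B_\rho'$, and for $\rho'<\rho$ and all $j$,
$$
\|\nabla w^\pm\|_{C^j(B_{\rho'}^\pm)}\le C(j,\rho,\rho',\kappa)\big(\|\nabla w^+\|_{L^2(B_\rho^+)}+\|\nabla w^-\|_{L^2(B_\rho^-)}\big).
$$
\end{lem}

\begin{proof}
Normalize the sum on the right to be at most one. Testing the last equation and using the trace inequality gives $|c|\le C$. Mollification in $x'$ preserves the system and makes the traces smooth, so it is enough to prove the estimate for smooth solutions. In $B_\rho^+$ put $v^+=w^+$, $v^-(x)=w^-(x',-x_3)$, and
$$
G_1=D_+v^+-D_-v^--c,\qquad G_2=D_-v^++D_+v^- .
$$
These functions are harmonic and bounded in $L^2$. On $B_\rho'$ we have $G_1=0$ and $\p_3G_2=D_-D_+h-D_+D_-h=0$. By odd and even reflection, all derivatives of $G_1,G_2$ are bounded in smaller half balls. Now
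$$
(D_+^2+D_-^2)v^+=D_+G_1+D_-G_2,\qquad (D_+^2+D_-^2)v^-=D_+G_2-D_-G_1,
$$
and $D_+^2+D_-^2$ is uniformly elliptic in $x'$. Apply its interior estimates to $\nabla v^\pm$ on each horizontal slice and integrate in $x_3$. This bounds all horizontal derivatives of $\nabla v^\pm$ in $L^2$. The other derivatives are then bounded because $\Delta v^\pm=0$. Finally, $\nabla h$ is determined by $D_\pm h=\p_3w^\pm$.
\end{proof}

\section{A height estimate and an energy identity}

Throughout this section $(u,p)$ is a solution in $B_1$, $0\in\Gamma$, and $U\in\cU_\kappa$ is horizontal. We write
$$b=u-U^\pm\quad\text{in }\Omega^\pm .$$
The first two lemmas use only the second line of \eqref{euler}. We begin by showing that small excess forces the sheet to be flat.

\begin{lem}\label{flat}
For every $\delta\in(0,r_0)$ there is $\eps_1(\delta)>0$, depending also on $M,\kappa$, such that if $E(0,1;U)\le\eps_1(\delta)$, then one of the sets $B_{r_0}\cap\{x_3\ge\delta\}$, $B_{r_0}\cap\{x_3\le-\delta\}$ lies in $\Omega^+$ and the other lies in $\Omega^-$.
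\end{lem}

\begin{proof}
Suppose the claim fails along a sequence with excess tending to zero. By Lemma \ref{geom} we may assume $\Gamma_k\to\Gamma$ and $U_k\to U$. In the limit $\dv(\chi^\pm U^\pm)=0$, that is, $D_+\chi^+=D_-\chi^+=0$ in $B_1$. Hence $\chi^+$ depends only on $x_3$, and $\Gamma\cap B_1$ is a union of horizontal discs, one of which is $B_1'$.

Suppose two of these discs have heights in $[-r_0,r_0]$. Choose three points of $B_{2r_0}\setminus\Gamma$ lying below, between and above them. Two of the points are in the same phase, so they are joined in that phase by a curve contained in $B_{(4M+2)r_0}\subset B_1$. This curve must cross a disc, which is impossible. So only $B_1'$ meets $\overline B_{r_0}$, and its two sides are in different phases because $\Gamma=\p\Omega^\pm$. The claim then holds for large $k$, a contradiction.
\end{proof}

Next we show that in $L^2$ the height is bounded linearly by the excess, even though $\Gamma$ need not be a graph. Let $r_1=r_0/2$ and $\mathcal C=B_{r_1}'\times(-r_1,r_1)$.

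\begin{lem}[Height estimate]\label{height}
Let $0<\delta\le r_0/16$ and $E(0,1;U)\le\eps\le\eps_1(\delta)$, and suppose that $\Omega^+$ is the upper phase in Lemma \ref{flat}. There is $a\in[-\delta,\delta]$ such that $m=\chi^+-\chi_{\{x_3>a\}}$ vanishes in $\mathcal C\cap\{|x_3|>\delta\}$ and
$$
\Big\|\int_{-r_1}^{r_1}|m|\,dx_3\Big\|_{L^2(B'_{r_1})}\le C\eps,\qquad \|(x_3-a)m\|_{L^2(\mathcal C)}\le C\delta^{1/2}\eps,
$$
with $C$ universal.
\end{lem}

\begin{proof}
For $x'\in B_{r_1}'$ let $g(x')$ be the largest $t\in(-r_1,r_1)$ with $(x',t)\in\Gamma$. Then $|g|\le\delta$, and in $\mathcal C$
$$
\chi^+=\chi_{\{x_3>g\}}+\chi_N,\qquad N=\mathcal C\cap\Omega^+\cap\{x_3<g\}.
$$
We claim that $|N|\le C\eps^2$. Given $x\in N$, let $z=(x',g(x'))\in\Gamma$, $t=|z-x|\le2\delta$ and $R=2t/r_0$. Then $x\in B_R(z)\subset B_1$, and both points $z\pm te_3$ belong to $\Omega^+$. Lemma \ref{flat}, rescaled to $B_R(z)$ and used with $r_0/4$ in place of $\delta$, shows that $E(z,R;U)>\eps_1(r_0/4)$. Thus the maximal function of $|b|^2\chi_{B_1}$ is universally bounded below on $N$. The weak $L^1$ inequality proves the claim.

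Let $n(x')\le2\delta$ be the length of the section of $N$ over $x'$. Then
\begin{equation}\label{overhang}
\|n\|_{L^1}\le C\eps^2,\qquad \|n\|_{L^2}^2\le C\delta\eps^2 .
\end{equation}
Put $H=g-n=r_1-\int_{-r_1}^{r_1}\chi^+dx_3$, so that $|H|\le\delta$. Fix $\sigma\in C_c^\infty(-r_1,r_1)$ equal to one on $[-r_1/2,r_1/2]$. Testing $\dv(\chi^\pm u)=0$ with $\psi(x')\sigma(x_3)$, where $\psi\in C_c^\infty(B_{r_1}')$, we find
$$
\Big|\int H\,D_\pm\psi\,dx'\Big|=\Big|\int\chi^\pm\, b\cdot\nabla(\psi\sigma)\Big|\le C\eps\|\psi\|_{H^1}.
$$
Since $U^\pm$ span the horizontal plane, $\|\nabla H\|_{H^{-1}(B_{r_1}')}\le C\eps$. Let $a$ be the mean of $H$. Ne\v cas' inequality $\|H-a\|_{L^2}\le C\|\nabla H\|_{H^{-1}}$ and \eqref{overhang} give $\|g-a\|_{L^2}\le C\eps$. The lemma follows from this, \eqref{overhang} and
$$
\int|m|\,dx_3\le|g-a|+n,\qquad \int(x_3-a)^2m^2\,dx_3\le|g-a|^3+4\delta^2n. \qedhere
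$$
\end{proof}

We now bring in the momentum equation. The useful feature of \eqref{virial} below is that its leading quadratic term is positive where $\nabla\zeta$ points upwards, while the terms which are linear in $w^\pm$ form a vertical derivative.

\begin{lem}[Energy identity]\label{identity}
Let $E(0,1;U)\le\eps\le1$ and $\Lambda\le\eps$. There are $w^\pm\in H^1(B_{r_0})$ and $c\in\R$ such that
\begin{equation}\label{split}
\|w^\pm\|_{H^1(B_{r_0})}\le C\eps,\qquad \|b-\nabla w^\pm\|_{L^2(\Omega^\pm\cap B_{r_0})}\le C\Lambda,
\end{equation}
and, for all $\zeta\in C_c^\infty(B_{r_0})$,
\begin{multline}\label{momentum}
\int\Big(b_3\,b\cdot\nabla\zeta-\tfrac12|b|^2\p_3\zeta\Big)+\sum_\pm\int\chi^\pm\big(\p_3w^\pm D_\pm\zeta-D_\pm w^\pm\p_3\zeta\big)\\
+c\int\chi^+\p_3\zeta=O(\Lambda),
\end{multline}
\begin{multline}\label{virial}
\int\Big(b_3\,b\cdot\nabla\zeta+\tfrac12|b|^2\p_3\zeta\Big)+\sum_\pm\int\chi^\pm\big(w^\pm\, b\cdot\nabla\p_3\zeta+\p_3(w^\pm D_\pm\zeta)\big)\\
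+c\int\chi^+\p_3\zeta=O(\Lambda).
\end{multline}
Here $|O(\Lambda)|\le C\Lambda\|\zeta\|_{C^1}$, with $C$ universal.
\end{lem}

\begin{proof}
Let $J^\pm=\curl A^\pm$, so that $\|J^\pm\|_{L^2(B_1)}\le C\Lambda$. The field
$$x\mapsto\int_0^1tJ^\pm(tx)\times x\,dt$$
has curl $J^\pm$ and $L^2(B_1)$ norm at most $2\|J^\pm\|_{L^2(B_1)}$. It differs from $A^\pm$ by a gradient, so we may assume $\|A^\pm\|_{L^2}\le C\Lambda$. By \eqref{vort}, $b=\nabla w^\pm+A^\pm$ in $\Omega^\pm\cap B_1$ for some functions $w^\pm$. Extending them by Lemma \ref{geom}(ii) and subtracting their means, we get \eqref{split}.

In $\Omega^\pm\cap B_1$ we have $u\in H^1_{loc}$, and \eqref{euler} gives
\begin{equation}\label{bern}
\nabla\big(p+\tfrac12|u|^2\big)=u\times J^\pm+F .
\end{equation}
The right side has $L^1$ norm at most $C\Lambda$. By Lemma \ref{geom}(ii) with $s=1$ and the Poincar\'e inequality, there are constants $c^\pm$ such that
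$$
p=c^\pm-U^\pm\cdot b-\tfrac12|b|^2+\pi\quad\text{in }\Omega^\pm\cap B_{r_0},\qquad\|\pi\|_{L^1(B_{r_0})}\le C\Lambda .
$$
Let $c=c^+-c^-$. Since $u_3=b_3$, the third component of the momentum equation says that
$$\int b_3\,u\cdot\nabla\zeta+p\,\p_3\zeta+F_3\zeta=0.$$
Insert the formula for $p$, and replace $b$ by $\nabla w^\pm$ in the terms which are linear in $b$. This gives \eqref{momentum}.

Next test $\dv(\chi^\pm u)=0$ with $w^\pm\p_3\zeta\in H^1_0(B_{r_0})$, and use \eqref{split} to replace $b\cdot\nabla w^\pm$ by $|b|^2$. We obtain
$$
\int|b|^2\p_3\zeta+\sum_\pm\int\chi^\pm\big(D_\pm w^\pm\p_3\zeta+w^\pm D_\pm\p_3\zeta+w^\pm\,b\cdot\nabla\p_3\zeta\big)=O(\Lambda).
$$
Adding this to \eqref{momentum} gives \eqref{virial}.
\end{proof}

\section{Improvement of flatness}

By Lemma \ref{flat} the excess measures the flatness of $\Gamma$. We now show that it decays.

\begin{lem}[Improvement of flatness]\label{improve}
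There are universal constants $\theta_0,C_0$ such that for each $\theta\in(0,\theta_0]$ the following holds with some $\eps_0=\eps_0(\theta,M,\kappa)>0$. Let $(u,p)$ be a solution in $B_1$ with $0\in\Gamma$, and let $U\in\cU_\kappa$. If
$$
E(0,1;U)\le\eps\le\eps_0,\qquad \Lambda\le\eps_0\eps^2,
$$
then there is a pair $\tilde U$ with
$$
|\tilde U-U|\le C_0\eps,\qquad E(0,\theta;\tilde U)\le C_0\theta\eps .
$$
\end{lem}

\begin{proof}
Let $\rho=r_1/2$ and $\theta_0=\rho/4$. The constant $C_0$ is fixed in Step 4. Suppose that for some $\theta$ the conclusion fails along a sequence of solutions with $\eps_k\to0$ and $\Lambda_k/\eps_k^2\to0$.

\medskip
\textbf{Step 1 -- Compactness.} After rotations and reflections we may assume that $U_k$ is horizontal, $U_k\to U$, and Lemma \ref{height} applies with numbers $\delta_k\to0$ and levels $a_k\to0$. We translate the $k$-th solution by $-a_ke_3$ and work in $B_\rho$. Thus
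$$
\chi_k^\pm=\chi_{\{\pm x_3>0\}}\pm m_k,\qquad m_k=0\ \text{ for }|x_3|>2\delta_k .
$$
Let $w_k^\pm,c_k$ be given by Lemma \ref{identity}, and let $h_k=-\int m_k\,dx_3$. Along a subsequence,
$$
w_k^\pm/\eps_k\rightharpoonup w^\pm\ \text{ in }H^1(B_\rho),\qquad h_k/\eps_k\rightharpoonup h\ \text{ in }L^2(B'_\rho),
$$
and $w_k^\pm/\eps_k$ converges strongly in $L^2$. Define $b=\nabla w^\pm$ in $B_\rho^\pm$. By \eqref{split},
$$\chi_k^\pm b_k/\eps_k\rightharpoonup\chi_{B_\rho^\pm}\,b\quad\text{in }L^2(B_\rho).$$
By \eqref{interior}, $b_k/\eps_k\to b$ locally uniformly in $B_\rho\setminus B_\rho'$.

We shall use the following fact. If $f_k\rightharpoonup f$ in $H^1_0(B_\rho)$, then
\begin{equation}\label{layer}
\frac1{\eps_k}\int m_kf_k\to-\int_{B_\rho'}hf,\qquad\frac1{\eps_k}\int m_k\,x_3\,\p_3f_k\to0 .
\end{equation}
The second limit follows from the second estimate of Lemma \ref{height}. For the first, extend $f_k$ by zero. On the support of $m_k$,
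$$|f_k(x)-f_k(x',0)|\le(2\delta_k)^{1/2}\|\p_3f_k(x',\cdot)\|_{L^2}.$$
The first estimate of Lemma \ref{height} therefore gives
$$\int m_kf_k=-\int_{B'_\rho} h_kf_k+O(\delta_k^{1/2}\eps_k).$$
The traces of $f_k$ converge strongly in $L^2(B_\rho')$, and \eqref{layer} follows.

\medskip
\textbf{Step 2 -- The limiting problem.} For $\psi\in C_c^\infty(B_\rho)$, the equation $\dv(\chi_k^\pm u_k)=0$ reads
$$
\pm\int m_k\,U_k^\pm\cdot\nabla\psi+\int\chi_k^\pm\,b_k\cdot\nabla\psi=0 .
$$
Dividing by $\eps_k$ and using \eqref{layer}, we obtain \eqref{weaklin}.

In \eqref{momentum} we have $\int\chi_k^+\p_3\zeta\to-\int_{B_\rho'}\zeta$, and the terms not containing $c_k$ are $O(\eps_k)$. So $c_k/\eps_k$ is bounded, and we may assume that it converges to some $c$. Divide \eqref{momentum} by $\eps_k$. The quadratic terms disappear in the limit, and
$$
\int_{B_\rho^\pm}\big(\p_3w^\pm D_\pm\zeta-D_\pm w^\pm\p_3\zeta\big)=\mp\int_{B_\rho'}w^\pm D_\pm\zeta .
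$$
Hence $D_+w^+-D_-w^-=c$ on $B_\rho'$. Thus $h$ and the restrictions of $w^\pm$ to $B_\rho^\pm$ solve \eqref{linear}. By Lemma \ref{smooth} they are smooth up to $B_\rho'$.

\medskip
\textbf{Step 3 -- No concentration.} Along a subsequence,
$$
\eps_k^{-2}\,b_k\otimes b_k\,dx\ \overset{*}{\rightharpoonup}\ b\otimes b\,dx+\mu\quad\text{in }B_\rho,
$$
where $\mu$ is a measure with values in the nonnegative symmetric matrices. By Step 1 it is supported on $B_\rho'$. We claim that $\mu=0$.

Use \eqref{virial} with $\zeta=x_3\eta$, $\eta\in C_c^\infty(B_\rho)$, and divide by $\eps_k^2$. On $B_\rho'$ we have $\zeta=0$ and $\nabla\zeta=\eta e_3$. For $f\in H^1_0(B_\rho)$ the integral of $\p_3(x_3f)$ over each half ball vanishes, so
$$
\int\chi_k^\pm\,\p_3(x_3f)=\pm\int m_k\,(f+x_3\p_3f).
$$
We apply this and \eqref{layer} with $f=\eps_k^{-1}w_k^\pm\,U_k^\pm\cdot\nabla\eta$ and with $f=\eta$. Since $\Lambda_k/\eps_k^2\to0$, the limit of \eqref{virial} is
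\begin{equation}\label{defect}
\int\eta\,d\big(\mu_{33}+\tfrac12\tr\mu\big)+I^++I^-=\int_{B_\rho'}h\,\big(w^+D_+\eta-w^-D_-\eta+c\eta\big),
\end{equation}
where, with $w=w^\pm$,
$$
I^\pm=\int_{B_\rho^\pm}\p_3w\,\nabla w\cdot\nabla\zeta+\tfrac12|\nabla w|^2\p_3\zeta+w\,\nabla w\cdot\nabla\p_3\zeta .
$$
As $w$ is harmonic, this integrand is the divergence of
$$\zeta\big(\p_3w\,\nabla w-\tfrac12|\nabla w|^2e_3\big)+\p_3\zeta\; w\nabla w.$$
Therefore, by \eqref{linear},
$$
I^\pm=\mp\int_{B_\rho'}\eta\,w^\pm\p_3w^\pm=\mp\int_{B_\rho'}\eta\,w^\pm D_\pm h=\pm\int_{B_\rho'}h\,D_\pm(\eta w^\pm).
$$
Because $D_+w^+-D_-w^-=c$, the sum $I^++I^-$ equals the right side of \eqref{defect}. So $\mu_{33}+\frac12\tr\mu=0$, and $\mu=0$. We conclude that
$$b_k/\eps_k\to b\quad\text{strongly in }L^2_{loc}(B_\rho).$$

\medskip
\textbf{Step 4 -- Decay of the excess.} Let $V^\pm$ be the value at $0$ of $\nabla w^\pm|_{B_\rho^\pm}$, and let $V=(V^+,V^-)$. By \eqref{split} and Lemma \ref{smooth} there is a universal $C_0$ such that
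$$
|V|\le C_0,\qquad|\nabla w^\pm-V^\pm|\le\tfrac12C_0\theta\ \text{ in }B_\theta^\pm .
$$
Put $\tilde U_k=U_k+\eps_kV$. The original center is now the point $-a_ke_3$, which tends to $0$. By Step 3,
$$
\limsup_{k\to\infty}\ \eps_k^{-1}E_k(-a_ke_3,\theta;\tilde U_k)\le\tfrac12C_0\theta .
$$
So the conclusion of the lemma holds for large $k$, contrary to our assumption.
\end{proof}

\section{The proofs of Theorem \ref{main} and Theorem \ref{partial}}

\textbf{Proof of Theorem \ref{main}.} We use Lemmas \ref{flat} and \ref{improve} with $\kappa/2$ in place of $\kappa$. Fix $\theta\le\theta_0$ with $C_0\theta\le\theta^{1/2}$. Let $\eps\le\eps_0(\theta)$ be a small universal constant, and choose $\bar\eps\le\min\{\eps/3,\eps_0\eps^2\}$. For $x\in\Gamma\cap B_{1/2}$ we then have $E(x,1/2;U)\le\eps$. We claim that there are pairs $U_j\in\cU_{\kappa/2}$, with $U_0=U$, such that
$$
E(x,\theta^j/2;U_j)\le\eps\theta^{j/2},\qquad|U_{j+1}-U_j|\le C_0\eps\theta^{j/2}.
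$$
Indeed, the solution rescaled from $B_{\theta^j/2}(x)$ has constant at most $\theta^j\Lambda\le\eps_0(\eps\theta^{j/2})^2$. So Lemma \ref{improve} applies at each step, and the pairs stay in $\cU_{\kappa/2}$ if $\eps$ is small. The limit $U(x)$ of the $U_j$ satisfies
\begin{equation}\label{campanato}
|U(x)-U|\le C\eps,\qquad E(x,r;U(x))\le C\eps r^{1/2}\quad\text{for }0<r\le1/2 .
\end{equation}
Comparing these estimates at two points, on the balls given by Lemma \ref{geom}(i), we get
$$|U(x)-U(y)|\le C\eps|x-y|^{1/2}.$$
Together with \eqref{interior} and \eqref{campanato}, this shows that in $B_{1/4}$ the field $u$ is $C^{0,1/2}$ up to $\Gamma$ from each side, with traces $U^\pm(x)$.

Let $\nu(x)$ be the unit vector in the direction of $U^+(x)\times U^-(x)$. It is $C^{0,1/2}$ on $\Gamma\cap B_{1/2}$, and it is $C\eps$-close to the direction of $U^+\times U^-$, which we take to be $e_3$. For $x,y\in\Gamma\cap B_{r_0/8}$ apply Lemma \ref{flat} in $B_r(x)$, with $r=2|x-y|/r_0$. By \eqref{campanato},
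$$
|(y-x)\cdot\nu(x)|\le\omega(|x-y|)\,|x-y|,
$$
where $\omega(t)\to0$ as $t\to0$, and $\omega\le1/10$ if $\eps$ is small. Hence each vertical line meets $\Gamma\cap B_{r_0/8}$ at most once. Lines close to the origin do meet it, by Lemma \ref{flat}. So near $0$ the sheet is the graph of a Lipschitz function, which is differentiable everywhere with normal $\nu$. This function is therefore $C^{1,1/2}$, with universal bounds. \qed

\medskip
\textbf{Proof of Theorem \ref{partial}.} (a) The field $J=\chi^\pm\chi_{B_1}\curl A^\pm$ is bounded, and $-\Delta u=\curl J$ in $\Omega^\pm\cap B_1$. Subtracting from $u$ the curl of the Newtonian potential of $J$, which is bounded and continuous, we obtain a bounded harmonic field in $\Omega^\pm\cap B_1$. In a Lipschitz domain, bounded harmonic functions have non-tangential limits almost everywhere for harmonic measure \cite{HW,JK}, and harmonic measure has the same null sets as $\mathcal H^2$ \cite{Da}. So $u^\pm(x)$ exist at almost every $x$, as limits in each of the regions $\{z:|z-x|\le T\dist(z,\Gamma)\}$, $T>1$.

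The part of $B_r(x)$ outside this region has measure at most $Cr^3/T$. Since $u$ is bounded,
$$E\big(x,r;(u^+(x),u^-(x))\big)\to0\quad\text{as }r\to0.$$
If the two limits are not parallel, Theorem \ref{main} applies in $B_r(x)$ for small $r$, with $\kappa$ depending on $x$. The converse is part of the definition of a regular point.

\smallskip
(b) We first claim that there is a universal $c_1\in(0,\bar\eps)$ with the following property. If $u$ is as in (b), $0\in\Gamma$ and $\Lambda\le c_1$, then
$$E(y,t;U)\le\bar\eps\quad\text{for some }y\in\Gamma\cap B_{1/2},\ t\in[c_1,1/2],\ U\in\cU_\kappa.$$

Otherwise there are counterexamples $u_k$ for $c_1=1/k$. Consider the rescalings $u_k(y_k+t_k\,\cdot)$ with $y_k\in\Gamma_k$, $y_k\to0$, $t_k\to0$ and $kt_k\to\infty$. Let $\mathcal T$ be the set of all their subsequential limits $(\Omega^+,\Omega^-,v)$, in the sense of Lemma \ref{geom} for the phases and in $L^2_{loc}(\R^3)$ for the fields. Such limits exist by Lemma \ref{geom} and \eqref{interior}, and the convergence is locally uniform in the phases. Each $v$ is harmonic in $\Omega^\pm$, and $|v|\le1/\kappa$. The set $\mathcal T$ is invariant under dilations and under moving the origin to another point of the sheet. By a diagonal argument it is sequentially compact.

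Let $S$ be the supremum of $|v(X)|$ over all elements of $\mathcal T$ and all $X\in\Omega^+$. By invariance we may restrict to points with $|X|=\dist(X,\Gamma)=1$, so by compactness $S$ is attained. For a maximizing element, $|v|^2$ has an interior maximum in the connected set $\Omega^+$, and $\Delta|v|^2=2|\nabla v|^2$. So $v$ equals a constant $U^+$ in $\Omega^+$. The elements of $\mathcal T$ with $v\equiv U^+$ in $\Omega^+$ form again a compact invariant set. Repeating the argument within this set, we find an element for which also $v\equiv U^-$ in $\Omega^-$.

Both phases of this element are unbounded and $M$-uniform, so each contains a point of $\p B_1$ at distance at least $1/M$ from the sheet. The hypothesis in (b) applies to the corresponding points for $u_k$, and gives $U=(U^+,U^-)\in\cU_\kappa$. But $E_k(y_k,t_k;U)\to0$ along the sequence which defines this element. This contradiction proves the claim.

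Now let $x\in\Gamma\cap B_1$ and let $r$ be small. By the claim and Theorem \ref{main}, $B_r(x)$ contains a ball of radius $c_1\bar\rho\,r$, centered on $\Gamma$, in which all points of $\Gamma$ are regular. Thus the regular set, which is open by definition, is dense. If $\Gamma$ is a Lipschitz graph, the same statement shows that the non-regular points of $\Gamma\cap B_{1/2}$ project onto a uniformly porous subset of $\R^2$. Such a set has dimension strictly less than two. \qed

\section{Appendix}

Here we prove Theorem \ref{analytic}. Let $\alpha=1/2$. We need a Schauder estimate for \eqref{linear}.

\begin{lem}\label{schauder}
Let $U\in\cU_\kappa$ be horizontal. Suppose that $v^\pm\in C^{1,\alpha}(\overline{B_1^\pm})$ and $g\in C^{1,\alpha}(\overline{B_1'})$ satisfy
\begin{equation}\label{inhom}
\begin{cases}
\Delta v^\pm=\dv f^\pm&\text{in }B_1^\pm,\\
\p_3v^\pm-f_3^\pm=D_\pm g,\quad D_+v^+-D_-v^-=f_0&\text{on }B_1',
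\end{cases}
\end{equation}
with $f=(f^+,f^-,f_0)\in C^{0,\alpha}$. Then the $C^{0,\alpha}$ norms of $\nabla v^\pm$ in $B_{1/2}^\pm$ and of $\nabla g$ in $B_{1/2}'$ are at most
$$C\big(\|f\|_{C^{0,\alpha}}+\|\nabla v^+\|_{L^\infty}+\|\nabla v^-\|_{L^\infty}\big).$$
\end{lem}

\begin{proof}
Subtract from $v^\pm$ solutions of $\Delta z^\pm=\dv f^\pm$, $\p_3z^\pm=f_3^\pm$ in $B_{3/4}^\pm$ which obey the classical Schauder estimate. This reduces us to the case $f^\pm=0$. Cut off $f_0$ outside $B_{2/3}'$. With $q$ as in \eqref{symbol}, define by Fourier transform in $x'$
$$
\hat g_0=\frac{|\xi|}{q(\xi)}\hat f_0,\qquad\hat v_0^\pm=\mp i\,\frac{U^\pm\cdot\xi}{q(\xi)}\,e^{-|\xi||x_3|}\hat f_0 .
$$
Then $(v_0^\pm,g_0)$ solves \eqref{inhom} with data $(0,0,f_0)$. The function $\nabla g_0$ and the traces of $\nabla v_0^\pm$ are obtained from $f_0$ by smooth multipliers which are homogeneous of degree zero. So they are controlled in $C^{0,\alpha}$, and so are the Poisson extensions $\nabla v_0^\pm$. The difference $(v^\pm-v_0^\pm,g-g_0)$ solves \eqref{linear} in $B_{2/3}$ with $c=0$, and Lemma \ref{smooth} applies. The bound for $\nabla g$ follows from the boundary conditions.
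\end{proof}

\textbf{Proof of Theorem \ref{analytic}.} By \eqref{bern}, near a regular point $p+|u|^2/2$ is affine in each phase. Hence \eqref{euler} gives
\begin{equation}\label{classical}
u^\pm\cdot\nu=0,\qquad\tfrac12|u^+|^2-\tfrac12|u^-|^2=\ell\quad\text{on }\Gamma,
\end{equation}
for an affine function $\ell$.

\medskip
\textbf{Step 1 -- Smoothness.} Assume that on the regular set $\Gamma\in C^{k,\alpha}$ and $u\in C^{k-1,\alpha}$ from each side. This is true for $k=1$, and we prove it for $k+1$. Center the coordinates at a regular point, so that $\Gamma=\{x_3=h(x')\}$ with $\nabla h(0)=0$ and $\Omega^+$ lies above $\Gamma$. Let $U^\pm=u^\pm(0)$. In the variables $y=(x',x_3-h(x'))$ the fields
$$
W=(u'+u_3\nabla h,\,u_3),\qquad V=(u',\,u_3-u'\cdot\nabla h)
$$
satisfy $\dv V=0$ and $\curl W=\lambda^\pm V$ in each half ball, and $V_3=0$ on the flat boundary. Both $V$ and $|u|^2/2$ are polynomials in $(\nabla h,W)$. Their differentials at $(0,U^\pm)$, in the direction $(\nabla g,\dot W)$, are
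\begin{equation}\label{diff}
\dot W-(D_\pm g)e_3\qquad\text{and}\qquad U^\pm\cdot\dot W .
\end{equation}
After a dilation, $(\nabla h,W)$ is as close as we wish to $(0,U^\pm)$ in $C^{0,\alpha}(B_1^\pm)$.

The extension of $V$ by zero from either half ball is divergence-free. By the Biot--Savart formula and the Schauder estimates for the Newtonian potential in a half ball, $\lambda^\pm V$ has a vector potential $a^\pm$ which is $C^{k,\alpha}$ up to the flat boundary. Thus $W=\nabla\varphi^\pm+a^\pm$ with $\varphi^\pm\in C^{k,\alpha}$.

Apply $k-1$ horizontal derivatives, followed by one horizontal difference quotient, to the equations $\dv V=0$, $V_3=0$ and the second equation in \eqref{classical}. Let $(v^\pm,g)$ be the result of applying the same operation to $(\varphi^\pm,h)$. These functions are $C^{1,\alpha}$, and they are bounded in $C^{0,\alpha}$ independently of the step size. By \eqref{diff} they solve \eqref{inhom}, where on every ball, in scaled norms,
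$$
\|f\|_{C^{0,\alpha}}\le\tau\|(\nabla v^\pm,\nabla g)\|_{C^{0,\alpha}}+C .
$$
Here $\tau$ is as small as we wish, and $C$ is independent of the step size. Lemma \ref{schauder}, the interior Schauder estimate and the usual interpolation and absorption argument \cite{Si} bound $(v^\pm,g)$ in $C^{1,\alpha}$ near $0$, uniformly in the step size. So $h\in C^{k+1,\alpha}$, and the horizontal derivatives of $\nabla\varphi^\pm$ of order $k$ are $C^{0,\alpha}$. The remaining derivatives are recovered from $\dv V=0$, in which $\p_3^2\varphi^\pm$ has coefficient $1+|\nabla h|^2$. Hence $u\in C^{k,\alpha}$, which completes the induction.

\medskip
\textbf{Step 2 -- Analyticity.} We use Morrey's theorem \cite[Sections 6.7--6.8]{Mo}. It states that a smooth solution of an analytic nonlinear system in a half ball, with analytic boundary conditions, is analytic up to the flat boundary near $0$, provided that the linearization at $0$ is elliptic and satisfies the complementing condition of Agmon, Douglis and Nirenberg. The folding of the two phases below is as in \cite{KNS}, and the second order form of the Beltrami equation is as in \cite{HTW}.

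Let $H$ be a harmonic function in a small upper half ball, smooth up to the flat boundary and equal to $h$ there. For large $L$ the maps
$$\Phi^\pm(y)=(y',H(y)\pm Ly_3)$$
parametrize the two sides of $\Gamma$ near $0$. The seven scalar unknowns $H$ and $v^\pm=u\circ\Phi^\pm$ satisfy $\Delta H=0$ and the equations $\Delta u+(\lambda^\pm)^2u=0$, written in the variables $y$. With $\nu=(-\nabla'H,1)$, they satisfy on $\{y_3=0\}$ the seven conditions
$$
\dv u^\pm=0,\quad\nu\cdot\curl u^\pm=0,\quad\nu\cdot v^\pm=0,\quad\tfrac12|v^+|^2-\tfrac12|v^-|^2=\ell(y',H).
$$
Give weight $3$ to $H$ and weight $2$ to $v^\pm$. Give weight $-1$ to the equation for $H$ and weight $0$ to the other equations. Give weight $-1$ to the first four boundary conditions and weight $-2$ to the last three. The principal part of the system is then diagonal and elliptic, and among the boundary conditions $H$ enters the principal part only through $\nu\cdot v^\pm$.

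Consider a decaying solution of the principal linearized problem at $0$, with horizontal frequency $\xi\ne0$ and boundary amplitudes $\hat H$, $\hat v^\pm=(\hat v'^\pm,\hat v_3^\pm)$. The first six boundary conditions become
$$
i\xi\cdot\hat v'^\pm\mp|\xi|\hat v_3^\pm=0,\qquad\xi^\perp\cdot\hat v'^\pm=0,\qquad\hat v_3^\pm=i(U^\pm\cdot\xi)\hat H .
$$
So $\hat v'^\pm=\pm(U^\pm\cdot\xi)\hat H\,\xi/|\xi|$, and the last condition reads
$$
0=U^+\cdot\hat v^+-U^-\cdot\hat v^-=\frac{q(\xi)}{|\xi|}\hat H .
$$
Since $U^\pm$ are not parallel, $\hat H=0$, and then $\hat v^\pm=0$. This is the complementing condition. Therefore $H$ and $v^\pm$ are analytic up to $\{y_3=0\}$, and the theorem follows. \qed

\end{document}
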